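\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\up}{v_{\uparrow}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Equidistribution of orbits at square times on square-tiled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Weyl's theorem on quadratic sequences holds on every square-tiled surface. If $(\varphi_t)$ is the straight-line flow with velocity $(v_1,v_2)$, and $1,v_1,v_2$ are rationally independent, then $(\varphi_{n^2}x)$ is equidistributed for every point $x$ with an infinite forward orbit. No Diophantine condition is needed. For any velocity of irrational slope, the averages along any real quadratic polynomial converge, and the limit is determined by a torus factor. Applications include billiards in polyominoes and a version along squares of Veech's Kronecker--Weyl theorem modulo $m$. The flows need not be rigid. We split an observable into boundedly many factors, each with rigidity times of its own, and use these times one after another.
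\end{abstract}

\section{Introduction}

\subsection{Orbits at square times}

Let $(\varphi_t)$ be a flow on a compact space $X$. We are interested in the behaviour of
\begin{equation}\label{avg}
\frac1N\sum_{n<N}f(\varphi_{n^2}x)
\end{equation}
for continuous $f$ and for \emph{every} starting point $x$. At almost every point these averages converge by a theorem of Bourgain \cite{Bo}. At individual points they may diverge even in uniquely ergodic systems. Symbolic examples were given by Pavlov \cite{Pa}, and continuous skew products over rotations by Kanigowski, Lema\'nczyk and Radziwi\l\l{} \cite{KLR}.

Positive results are scarce. Weyl's theorem covers linear flows on tori, and Leibman \cite{Le} extended it to nilsystems. Mauduit and Rivat \cite{MR} treated the sum of digits of squares, and automatic sequences are studied in \cite{ADM}. For horocycle flows, equidistribution along squares is a case of a conjecture of Shah \cite{Sh}. Venkatesh \cite{Ven} proved it on compact surfaces with $n^{1+\delta}$ in place of $n^2$, for small $\delta$; later progress is described in the introduction to \cite{An}. Kasprzak \cite{Ka} proved that square orbits equidistribute in uniquely ergodic systems satisfying a strong quantitative rigidity condition. This gave the first weakly mixing examples.

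We consider the same problem for straight-line flows on flat surfaces. A \emph{square-tiled surface} is a connected surface obtained from finitely many unit squares by gluing right sides to left sides and top sides to bottom sides by translations. In continuous time these flows are well understood: in a direction of rational slope all regular orbits are closed, and in any other direction the flow is uniquely ergodic \cite{Ve2,GJ}. See \cite{BCY} for related Kronecker--Weyl type theorems. However, we have not found in the literature any translation flow of genus at least two whose regular orbits are all known to equidistribute at square times. The theorem of \cite{Ka} cannot cover all square-tiled surfaces and directions. Indeed, Ferenczi and Hubert \cite{FH} showed that in genus at least two the flow is not rigid when the slope is badly approximable.

\subsection{Main results}

Let $X$ be a square-tiled surface with normalized area $\mu$, and let $(\varphi_t)$ be the straight-line flow with velocity $v=(v_1,v_2)$. We call $x\in X$ \emph{regular} if its forward orbit never meets a cone point.

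\begin{thm}\label{main}
Assume that $1,v_1,v_2$ are linearly independent over $\mathbb{Q}$. Then for every regular $x\in X$ and every $f\in C(X)$ we have
\[
\lim_{N\to\infty}\frac1N\sum_{n<N}f(\varphi_{n^2}x)=\int_X f\,d\mu .
\]
\end{thm}

The assumption is necessary, as one sees by projecting $X$ to $\R^2/\Z^2$. For flows of unit speed it excludes only countably many directions.

Theorem \ref{main} follows from a more precise statement. The surface $X$ has a largest torus factor $Y$, described in Section \ref{surf}. We write $f_Y$ for the average of $f$ over the fibres of $X\to Y$.

\begin{thm}\label{general}
Assume that $v$ has irrational slope. Let $P$ be a real quadratic polynomial with positive leading coefficient. Then for every regular $x\in X$ and every $f\in C(X)$ we have
\[
\lim_{N\to\infty}\frac1N\sum_{n<N}(f-f_Y)(\varphi_{P(n)}x)=0 .
\]
\end{thm}

The finitely many $n$ with $P(n)<0$ are omitted here. On the torus $Y$, and on closed orbits, Weyl's theorem applies. So the averages \eqref{avg} converge for every velocity and every regular point. In Section \ref{examples} we deduce the following two statements.

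\begin{cor}\label{billiard}
Consider a billiard table with connected interior which is a finite union of squares of the unit grid, for instance an L-shaped table. Suppose that $1,\cos\vartheta,\sin\vartheta$ are rationally independent. If a ball starts with unit speed at angle $\vartheta$ and never hits a corner, then its positions at times $1,4,9,\ldots$ are equidistributed in the table.
\end{cor}

\begin{cor}\label{modm}
Let $\alpha$ be irrational, $\beta\in(0,1)$ rational, $y\in\R$ and $m\ge2$. Then the sequence
\[
\#\{0\le k<n^2:\ \{y+k\alpha\}<\beta\},\qquad n=1,2,\ldots,
\]
is equidistributed modulo $m$.
\end{cor}

With $n$ in place of $n^2$, the problem in Corollary \ref{modm} goes back to Veech \cite{Ve1}.

Part of our argument resembles the key step of \cite{Ka}. There one averages over multiples of a rigidity time. This leaves the observable almost unchanged, while it spreads out the arithmetic information carried by the squares. In our setting the observable may have no rigidity times. We write it as a sum of products of boundedly many factors, each attached to a range of denominators of the slope. For each factor but one, we find a shift of $n$ which leaves that factor unchanged at time $P(n)$. The Cauchy--Schwarz inequality then removes these factors. Two further families of periods show that the shifts do move the remaining factor. Finally, the monodromy around a cone point produces cancellation in what is left.

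Two ideas are borrowed. Removing the top digits by a short shift comes from Mauduit and Rivat \cite{MR}. Removing blocks of digits by repeated differencing comes from Spiegelhofer \cite{Sp}; it was adapted to Fibonacci numeration in \cite{DMS}. In base $q$ the lowest digits of $n^2$ are fixed by adding a power of $q$ to $n$. This has no analogue for an irrational slope, and we use a shift depending on $n$ instead. The argument in Section \ref{cancel} is in the spirit of Masur's criterion \cite{Ma}.

\subsection{Open questions}

\begin{question}
Does Theorem \ref{general} hold for polynomials of degree three or more?
\end{question}

\begin{question}
Is there an analogue of Theorem \ref{main} for Veech surfaces which do not cover a torus, such as the regular octagon?
\end{question}

\section{Notation and facts}

\subsection{General}

For $y$ in $\R$ or $\R^2$, we write $\norm y$ for the distance from $y$ to the integer points, in the maximum norm. We write $\norm y_W$ for the distance to $W\Z$ or $W\Z^2$. The $L^2$ norm is $\norm\cdot_2$, and $\E$ denotes an average. The notation $a\asymp b$ means $a\ll b\ll a$. Implied constants may depend on $X$, $v$ and $P$. A range such as $n<N$ consists of nonnegative integers.

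\begin{fact}[\cite{Sc}]\label{schmidt}
There is an absolute constant $c>0$ such that for all $y\in\R^2$ and $Z\ge1$, some integer $1\le n\le Z$ satisfies $\norm{n^2y}\ll Z^{-c}$.
\end{fact}

The next fact follows from the Erd\H{o}s--Tur\'an inequality and van der Corput's second derivative test; see \cite{KN}.

\begin{fact}\label{disc}
Let $P$ be a monic real quadratic polynomial, $\theta\ne0$, $y\in\R$ and $H\ge1$. The discrepancy of $(y+\theta P(n))_{n<N}$ modulo $1$ is
\[
\ll H^{-1}+(H\abs\theta)^{1/2}+N^{-1}\abs\theta^{-1/2}.
\]
\end{fact}

We also use the standard box inequality, which is obtained by $L$ applications of the Cauchy--Schwarz inequality.

\begin{fact}\label{box}
Let $F,F_0,\ldots,F_{L-1}$ be functions of $\ell=(\ell_0,\ldots,\ell_{L-1})\in\{0,\ldots,I-1\}^L$ with values in $[-1,1]$. Assume that $F_k$ does not depend on $\ell_k$. Then
\[
\Bigl|\E_\ell\, F(\ell)\prod_kF_k(\ell)\Bigr|^{2^L}\le\E_{\ell,\ell'}\prod_{\omega\in\{0,1\}^L}F(\ell^\omega),
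\qquad\text{where }\ \ell^\omega_k=\ell_k+\omega_k(\ell_k'-\ell_k).
\]
\end{fact}

\subsection{Continued fractions}

From now on $v$ has irrational slope. After applying a symmetry of the square we may assume that $v_1>0$ and $\alpha=v_2/v_1\in(0,1)$. Let $a_i$ be the partial quotients of $\alpha$ and $p_i/q_i$ its convergents. Put $\up=(0,1)$ and
\[
\lambda_i(z_1,z_2)=q_iz_2-p_iz_1,\qquad \theta_i=\lambda_i(v).
\]
Then
\begin{equation}\label{cf}
\lambda_{i+1}=a_{i+1}\lambda_i+\lambda_{i-1},\qquad \abs{\theta_i}\asymp 1/q_{i+1},\qquad\lambda_i(\up)=q_i .
\end{equation}
The pair $(\lambda_i,\lambda_{i+1})$ defines an element of $GL_2(\Z)$. We call it the \emph{coordinates of level $i$} on $\T^2=\R^2/\Z^2$.

\begin{fact}\label{geom}
In the coordinates of level $i$, the vectors $q_{i+1}v$ and $\up/q_{i+1}$ form a matrix which is bounded, together with its inverse, uniformly in $i$.
\end{fact}

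Indeed, the entries are bounded by \eqref{cf}, and the determinant is $\pm v_1$.

\subsection{Square-tiled surfaces}\label{surf}

The natural map $\pi:X\to\T^2$ is a finite covering over $\T^2\setminus\{0\}$. Let $G$ be its monodromy group, and let $W=\abs G$. The commutator subgroup $G'$ is generated by the conjugates of the monodromy of a small loop around $0$. Identifying points of a fibre which lie in one $G'$-orbit gives an unbranched cover $Y$ of $\T^2$. Thus $Y=\R^2/\Lambda$ for a subgroup $\Lambda\subset\Z^2$ of finite index. For $f\in C(X)$, the average $f_Y$ over the fibres of $X\to Y$ (with multiplicities) is continuous and has the same integral as $f$. We regard it as a function on either $Y$ or $X$.

For $z\ne0$, let $E_z$ be the space of real functions on $\pi^{-1}(z)$ with sum zero on each $G'$-orbit, with the usual inner product. These spaces form a flat bundle $E$ over $\T^2\setminus\{0\}$. No nonzero vector of $E_z$ is fixed by $G'$.

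Suppose that the forward orbit of $x$ avoids $\pi^{-1}(0)$. Let $z(t)=z(0)+tv\in\R^2$ be a lift of $\pi(\varphi_tx)$. Let $\xi(t)\in E_{z(t)}$ be the orthogonal projection of the indicator function of the point $\varphi_tx$. Then $\xi(t)$ is parallel along the orbit, $\abs{\xi(t)}\le1$, and
\begin{equation}\label{section}
(f-f_Y)(\varphi_tx)=\langle f,\xi(t)\rangle,
\end{equation}
where $f$ is restricted to the fibre over $z(t)$.

The points of $\T^2$ at which neither $\lambda_i$ nor $\lambda_{i+1}$ is an integer form an open parallelogram. Over it we fix a parallel orthonormal frame $(e_{i,a})_a$ of $E$, called the \emph{frame of level $i$}.

\begin{defn}
The \emph{$i$-th digit} of $z\in\R^2$ is $c_i(z)=\lfloor\lambda_i(z)\rfloor\bmod W$.
\end{defn}

\begin{lem}\label{digits}
Let $i<i'$. On the set where none of $\lambda_i,\ldots,\lambda_{i'+1}$ is an integer, $\langle e_{i,a}(z),e_{i',b}(z)\rangle$ is a function of the digits $c_i(z),\ldots,c_{i'+1}(z)$.
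\end{lem}

\begin{proof}
By multiplying transition matrices we reduce to $i'=i+1$. The strip $0<\lambda_{i+1}<1$ in $\R^2$ contains no lattice point, so the pullback of $E$ has a parallel orthonormal frame over it. The lattice vector with $\lambda_i=1$ and $\lambda_{i+1}=0$ preserves the strip and has $\lambda_{i+2}=1$. It acts on this frame by an orthogonal matrix whose $W$-th power is the identity.

In this frame, the frames of levels $i$ and $i+1$ are therefore $R^{\lfloor\lambda_i\rfloor}C$ and $R^{\lfloor\lambda_{i+2}\rfloor}C'$, with constant orthogonal matrices $R,C,C'$ and $R^W=1$. So on the strip the transition matrix depends only on $c_{i+2}-c_i$. A general point can be moved into the strip by a lattice vector with $\lambda_i=0$. This shows that in general the matrix depends only on $c_{i+2}-a_{i+2}c_{i+1}-c_i$ modulo $W$.
\end{proof}

\section{Cancellation from a cone point}\label{cancel}

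In this section we fix $L$, on which implied constants may depend. We also fix points $w_\omega\in\T^2$ for $\omega\in\{0,1\}^L$, with $w_0=0$. Consider the flat bundle with fibres
\[
\bigotimes_\omega E_{z+w_\omega},
\]
which is defined away from the points $-w_\omega$. Parallel transport along the vectors $tv$ and $y\up$ defines two strongly continuous groups $(U_t)$ and $(V_y)$ of isometries of its $L^2$ sections.

\begin{defn}
Let $0<\eta<1/10$. An index $j$ is \emph{$\eta$-isolating} if $\norm{\lambda_j(w_\omega)}\ge\eta$ for all $\omega\ne0$.
\end{defn}

\begin{lem}\label{gap}
If $j$ is $\eta$-isolating and $Q=q_{j+1}$, then every $L^2$ section $\psi$ satisfies
\[
\norm\psi_2\ll_\eta\Delta:=\sup_{\abs t\le Q}\norm{U_t\psi-\psi}_2+\sup_{\abs y\le1/Q}\norm{V_y\psi-\psi}_2 .
\]
\end{lem}

\begin{proof}
We work in the coordinates of level $j$. A \emph{staircase} is a path made of $O(1)$ segments of length $O(1)$, each parallel to $v$ or $\up$. By Fact \ref{geom}, parallel transport along all translates of a given staircase is a product of $O(1)$ operators from the definition of $\Delta$. So it moves $\psi$ by $O(\Delta)$. By the same fact, any segment of bounded length can be approximated within $1/10$ by a staircase with the same ends.

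Let $z_0=(1/2,1/2)$. Choose staircase loops $\Gamma_1,\Gamma_2$ at $z_0$ which approximate in this way the horizontal and vertical circles through $z_0$. Let $\Pi$ be an open parallelogram centred at $0$, with sides parallel to $v$ and $\up$, diameter less than $\eta$ and area $\gg\eta^2$. Let $\Gamma_0$ be a staircase which goes from $z_0$ to a corner of $\Pi$, travels once around $\Pi$, and returns along the same route.

Translate these three loops by $y\in\Pi$. For almost every $y$ they avoid all the points $-w_\omega$. The translates of $\Gamma_1$ and $\Gamma_2$ generate the fundamental group of $\T^2\setminus\{0\}$. The parallelogram $\Pi+y$ contains $0$, and it contains no $-w_\omega$ with $\omega\ne0$, since $j$ is isolating.

Now let $\Gamma$ run over the words of length at most $W$ in $\Gamma_1,\Gamma_2$. The holonomy of the translate of $\Gamma\Gamma_0\Gamma^{-1}$ is trivial on every tensor factor with $\omega\ne0$. On the factor $\omega=0$ these holonomies generate $G'$. Each element of $G'$ is a product of at most $W$ generators, and the average of $G'$ acts as zero on $E$. Hence, for almost every $z\in z_0+\Pi$, the norm $\abs{\psi(z)}$ is at most a constant times the sum of the distances by which these holonomies move $\psi(z)$. Integrating gives
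\[
\norm{\psi\mathbf 1_{z_0+\Pi}}_2\ll\Delta .
\]
Every translation of $\T^2$ is realized by a staircase, so the same bound holds for every translate of $z_0+\Pi$. Averaging its square over all translates gives $\eta^2\norm\psi_2^2\ll\Delta^2$.
\end{proof}

\begin{lem}\label{mean}
Let $i_-<j_1<\dots<j_T<i_+$, and put
\[
Q_0=q_{i_-+1},\qquad Q_l=q_{j_l+1}\quad(1\le l\le T),\qquad Q_{T+1}=q_{i_++1}.
\]
Assume that $Q_{l+1}\ge RQ_l$ for all $l$, and that at least $T/2$ of the indices $j_l$ are $\eta$-isolating. Then the function $b_*(z)=\langle e_{i_-,a}(z),e_{i_+,b}(z)\rangle$ satisfies
\[
\Bigl|\int_{\T^2}\prod_\omega b_*(z+w_\omega)\,dz\Bigr|\ll_\eta T^{-1/2}+R^{-1/4}.
\]
\end{lem}

\begin{proof}
The integral equals $\langle\sigma_-,\sigma_+\rangle$, where $\sigma_-(z)=\bigotimes_\omega e_{i_-,a}(z+w_\omega)$ and $\sigma_+(z)=\bigotimes_\omega e_{i_+,b}(z+w_\omega)$. Both sections have length one almost everywhere. Transport changes a frame only when the path crosses a side of its parallelogram. So \eqref{cf} gives
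\begin{equation}\label{almost}
\norm{V_y\sigma_--\sigma_-}_2^2\ll\abs yQ_0,\qquad\norm{U_t\sigma_+-\sigma_+}_2^2\ll\abs t/Q_{T+1}.
\end{equation}
Moreover, $V_yU_t\sigma_-$ and $U_tV_y\sigma_-$ agree at $z$ unless the parallelogram spanned there by $tv$ and $y\up$ contains one of the points $-w_\omega$. Thus
\begin{equation}\label{comm}
\norm{V_yU_t\sigma_--U_tV_y\sigma_-}_2^2\ll\abs{ty}.
\end{equation}

Let $A_r$ be the average of $U_t$ over a centred Gaussian $t$ with standard deviation $r$. Put $r_l=\sqrt{Q_lQ_{l+1}}$ and $\psi_l=A_{r_l}\sigma_-$ for $0\le l\le T$. In the spectral decomposition of $(U_t)$, the operator $A_r$ is multiplication by a positive function which decreases with $r$. Therefore
\[
\sum_{l=1}^T\norm{\psi_{l-1}-\psi_l}_2^2\le\sum_{l=1}^T\bigl(\norm{\psi_{l-1}}_2^2-\norm{\psi_l}_2^2\bigr)\le1 .
\]
So we can choose $l$ such that $j_l$ is isolating and $\norm{\psi_{l-1}-\psi_l}_2^2\le2/T$.

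For $\abs t\le Q_l$ we have $\norm{U_t\psi_l-\psi_l}_2\ll Q_l/r_l\le R^{-1/2}$. For $\abs y\le1/Q_l$, the estimates \eqref{almost} and \eqref{comm} give
\[
\norm{V_y\psi_{l-1}-\psi_{l-1}}_2\ll(Q_0/Q_l)^{1/2}+(r_{l-1}/Q_l)^{1/2}\ll R^{-1/4}.
\]
Lemma \ref{gap} now shows that $\norm{\psi_l}_2\ll_\eta T^{-1/2}+R^{-1/4}$. Finally, $A_{r_l}$ is self-adjoint, and by \eqref{almost} it moves $\sigma_+$ by $O(R^{-1/4})$. Hence $\langle\sigma_-,\sigma_+\rangle=\langle\psi_l,\sigma_+\rangle+O(R^{-1/4})$.
\end{proof}

\section{Rigidity at separate scales}

In this section we prove Theorem \ref{general}. Rescaling $v$, we may assume that $P$ is monic, so that
\begin{equation}\label{taylor}
P(n+h)-P(n)=P'(n)h+h^2,\qquad P'(n+h)=P'(n)+2h .
\end{equation}
The orbit of $x$ meets $\pi^{-1}(0)$ at most once. Moving $x$ forward and subtracting a constant from $P$, we may assume that it never does. We also assume that $f$ is real, and that its restriction to each fibre has norm at most $1$.

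Two large integers $I$ and $T$ will be chosen at the end. Until then they are fixed, implied constants may depend on them, and $N\to\infty$.

\subsection{Scales and periods}

There is an absolute constant $C_0$ such that, for every large $Z$, some positive integer $d\le Z^{C_0-6}$ satisfies
\begin{equation}\label{d}
\norm{dv}_W\le Z^{-16},\qquad\norm{d^2v}_W\le Z^{-16}.
\end{equation}
Indeed, by Fact \ref{schmidt} there is an absolute $C$ such that for any $d_1$ we can find $d_2\le Z^C$ with $\norm{d_2^2d_1^2v}_W\le Z^{-16}$. It remains to choose $d_1\le Z^{2C+33}$ with $\norm{d_1v}_W\le Z^{-C-16}$ by Dirichlet's theorem, and to take $d=d_1d_2$.

We fix absolute constants
\[
\delta>0,\qquad\rho=50\delta,\qquad\kappa=11\rho,\qquad\nu=C_0\kappa,
\]
with $\delta$ so small that $\nu\le10^{-3}$.

Large partial quotients have to be discounted when we measure scales. Let $\iota$ be the index with $q_\iota\le N<q_{\iota+1}$, and put $A=\iota^{10}$. Define $M$ and numbers $\gamma_i$ by
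\[
M^{2\gamma_i}=\prod_{l=1}^{i}\min(a_l+1,A),\qquad\gamma_\iota=1 .
\]
Then $2^{\iota/2}\le M\le A^{\iota/2}$. Hence $M\to\infty$, $A=M^{o(1)}$, and $\gamma_{i+1}-\gamma_i=o(1)$ uniformly in $i$. Since $(a_l+1)(a_{l-1}+1)\le(a_la_{l-1}+1)^2\le(q_l/q_{l-2})^2$ and $a_l+1\le2q_l/q_{l-1}$, we have
\begin{equation}\label{growth}
q_{i'}/q_i\gg M^{\gamma_{i'}-\gamma_i}\qquad\text{for }i\le i'.
\end{equation}
In particular $M\ll N$. We fix $d$ as in \eqref{d} with $Z=M^\kappa$, so that $d\le M^{\nu-6\kappa}$.

For an interval of indices $J=[i,i']$, we call $\gamma_{i'}-\gamma_i$ its \emph{width}, and we put
\[
D_J(z)=\max_{l\in J}\norm{\lambda_l(z)}_W .
\]
This defines a translation-invariant pseudometric on $\R^2/W\Z^2$.

\begin{lem}\label{cover}
If $J$ has width at most $\beta$, then $\R^2/W\Z^2$ is a union of at most $M^{4\beta+o(1)}$ measurable sets of $D_J$-diameter at most $1/A$. If $J$ has width at most $\delta$, then for any $z,z'\in\R^2$ there is an integer $1\le h\le M^{9\delta}$ with $D_J(hz)\le1/A$ and $D_J(hz')\le1/A$.
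\end{lem}

\begin{proof}
Divide $\R/W\Z$ into $WA$ equal arcs, and classify points by the arcs containing $\lambda_l(z)$ for $l\in J$. Suppose that the arcs of $\lambda_{l-1}$ and $\lambda_l$ are given. By \eqref{cf}, the number of possible arcs for $\lambda_{l+1}$ is at most
\[
\min(a_{l+1}+3,WA)\le\min(a_{l+1}+1,A)^2 .
\]
So there are at most $(WA)^2M^{4\beta}$ classes. The second statement follows from the pigeonhole principle applied to the pairs $(hz,hz')$.
\end{proof}

Let $i_0,i_1,i_2$ be the least indices $i$ for which $q_{i+1}$ exceeds $M^\kappa$, $M^{2\nu}$ and $NM^\delta$, respectively. By \eqref{growth},
\[
\gamma_{i_1}\le2\nu+o(1),\qquad1\le\gamma_{i_2}\le1+\delta+o(1).
\]
Also $i_0\to\infty$ and $i_2\ll\iota+\log M$, so $i_2\le A^{1/5}$ for large $N$.

We now select a central scale, together with two families of periods.

\begin{lem}\label{periods}
For large $N$ there are $\gamma_*\in[1/4,2/5]$, indices $j_1<\dots<j_T$ with $\gamma_{j_l}=\gamma_*+l\delta/T+o(1)$, and positive integers $m_l,m_l'$ with the following properties, where $Q_l=q_{j_l+1}$.
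\begin{enumerate}
\item[(a)] $Q_lM^{-3\nu}\le m_l\le Q_lM^{-2\nu}$ and $\norm{m_lv}_W\le M^{-7\nu}$.
\item[(b)] $m_l'\asymp Q_lM^{-10\delta}$, and $\norm{\lambda_i(m_l'v)}_W\le M^{-30\delta}$ whenever $i\ge i_1$ and $\abs{\gamma_i-\gamma_*}\ge\rho-\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Try the values $\gamma_*=1/4+r/100$ for $r=1,\ldots,15$, choosing the indices $j_l$ for each of them. Put $H=M^\nu$. Suppose that (a) fails in all fifteen cases. Then there are numbers $B_r\ge1$ with $B_{r+1}\ge H^2B_r$, such that no integer $m\in[B_r,HB_r]$ satisfies $\norm{mv}_W\le H^{-7}$.

Consider the integers $n=\sum_rk_r\lceil2B_r\rceil$ with $0\le k_r<H/4$. The difference of two of them with distinct coefficient vectors lies, up to sign, in one of the intervals $[B_r,HB_r]$. So the points $nv$ form an $H^{-7}$-separated subset of $\R^2/W\Z^2$ with at least $(H/4)^{15}$ elements. Such a set has $O(H^{14})$ elements, which is a contradiction. We fix a value of $\gamma_*$ for which (a) holds.

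For (b), let $k$ be the last index with $Wq_k/v_1\le Q_lM^{-10\delta}$. By \eqref{growth} we have $\gamma_k\ge\gamma_*-10\delta-o(1)$. Let $\tau=bWq_k/v_1$ be the largest multiple of $Wq_k/v_1$ not exceeding $Q_lM^{-10\delta}$, and let $m_l'=\lceil\tau\rceil$. Then $b\ll q_{k+1}/q_k$, and
\[
\tau v\equiv bW(q_k\alpha-p_k)\up=O(1/q_k)\,\up\pmod{W\Z^2}.
\]
If $i\ge i_1$ and $\gamma_i\le\gamma_*-49\delta$, it follows that
\[
\norm{\lambda_i(m_l'v)}_W\ll q_i/q_k+\abs{\theta_i}\ll M^{-39\delta+o(1)} .
\]
If $\gamma_i\ge\gamma_*+49\delta$, then $\abs{m_l'\theta_i}\ll Q_l/q_{i+1}\ll M^{-48\delta+o(1)}$.
\end{proof}

Choose indices $i_\pm$ with $\gamma_{i_\pm}=\gamma_*\pm\rho+o(1)$. Put $J_*=[i_-,i_++1]$ and $D_*=D_{J_*}$. The next lemma says that short progressions with difference $P'(n)v$ are usually well distributed at the resolution given by $D_*$.

Let $\chi$ be the function $\max(0,1-AD_*/2)$ on $\R^2/W\Z^2$, normalized to have mean $1$. Put $S=\lfloor M^{10\rho}\rfloor$ and
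\[
g_n(z)=\E_{s<S}\,\chi\bigl(z-sP'(n)v\bigr).
\]

\begin{lem}\label{short}
We have $\E_{n<N}\norm{g_n-1}_2^2=o(1)$.
\end{lem}

\begin{proof}
By Lemma \ref{cover}, the set $\{D_*\le1/A\}$ has normalized measure at least $M^{-8\rho-o(1)}$. So the convolution $K=\chi*\chi$ is bounded by $M^{9\rho}$, and is $M^{9\rho}$-Lipschitz for $D_*$. It has mean $1$, and
\[
\norm{g_n-1}_2^2=\E_{s,s'<S}\,K\bigl((s-s')P'(n)v\bigr)-1 .
\]
The terms with $s=s'$ contribute $o(1)$.

Fix $s\ne s'$. As $n$ varies, $(s-s')P'(n)$ runs through a progression with step at most $2S$, spanning an interval of length at least $N$. For $i\in J_*$ we have $1/5\le\gamma_i\le1/2$, and so $\abs{\theta_i}\ll M^{-1/5}$. We may therefore replace the average over $n$ by the average of $K(tv)$ over all real $t$ in this interval. The error is $O(M^{19\rho-1/5})$.

Choose $k$ with $\gamma_k=3/4+o(1)$. We next replace $K(tv)$ by the average of $K(tv+y\up)$ over $0\le y\le M^{1/10}/q_{k+1}$. By \eqref{growth} we have $D_*(y\up)\le M^{-1/10}$, so the error is $O(M^{9\rho-1/10})$.

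We are now averaging $K$ over a parallelogram. Since $N/q_{k+1}\ge M^{1/5}$, Fact \ref{geom} shows that in the coordinates of level $k$ its sides have length $\gg M^{1/10}$ and its angles are bounded below. Up to a proportion $O(M^{-1/10})$ of its area, it is a union of fundamental domains of $W\Z^2$. So the average is $1+O(M^{9\rho-1/10})$. All these errors are $o(1)$.
\end{proof}

\subsection{Splitting the observable}

We write $z_n=z(P(n))$.

\begin{defn}
An integer $n$ is \emph{good} if $\norm{\lambda_i(z_n)}\ge A^{-1/2}$ for all $i_0-1\le i<i_2$, and neither $\lambda_{i_2}(z(t))$ nor $\lambda_{i_2+1}(z(t))$ is an integer for any $t\in[P(n),P(n+I)]$.
\end{defn}

\begin{lem}\label{good}
All but $o(N)$ integers $n<N$ are good.
\end{lem}

\begin{proof}
For $i_0\le i<i_2$ we have $(NM^\delta)^{-1}\ll\abs{\theta_i}\ll M^{-\kappa}$. By Fact \ref{disc} with $H=A$, the first condition fails at the index $i$ for $O(NA^{-1/2})$ values of $n$. There are at most $A^{1/5}$ such indices. For $i=i_0-1$ we have $M^{-\kappa}\ll\abs{\theta_i}=o(1)$, and Fact \ref{disc} with $H=\abs{\theta_i}^{-1/2}$ gives $o(N)$ exceptions.

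The forms $\lambda_{i_2}$ and $\lambda_{i_2+1}$ change at nonzero speed $O(1/(NM^\delta))$ along the orbit. So they take integer values at $O(1+NM^{-\delta})$ times up to $P(N+I)$. Each such time affects $O(1)$ values of $n$.
\end{proof}

\begin{lem}\label{split}
For good $n$, the value $(f-f_Y)(\varphi_{P(n)}x)$ is a sum of products
\[
b_*(z_n)\,b_0(n)\,b_1(n)\cdots b_{L-1}(n).
\]
Here $L$ is bounded by an absolute constant, the number of products is bounded in terms of $X$ alone, and the factors take values in $[-1,1]$. They have the following forms.
\begin{itemize}
\item $b_*(z)=\langle e_{i_-,a}(z),e_{i_+,b}(z)\rangle$ for some $a,b$.
\item $b_0(n)$ is the product of some $\langle f,e_{i_0-1,a}(z_n)\rangle$ and a function of $c_{i_0-1}(z_n)$.
\item $b_1(n)$ is the product of some $\langle e_{i_2,a}(z_n),\xi(P(n))\rangle$ and a function of $c_{i_2}(z_n),c_{i_2+1}(z_n)$.
\item For $k\ge2$, $b_k(n)$ is a function of the digits $c_i(z_n)$ with $i$ in an interval $J_k$. This interval has width at most $\delta$, and $\abs{\gamma_i-\gamma_*}\ge\rho-\delta$ on it. It is contained either in $[i_0,i_1)$ or in $[i_1,i_2)$.
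\end{itemize}
\end{lem}

\begin{proof}
Choose $O(1/\delta)$ levels, running from $i_0-1$ to $i_2$ and including $i_1$. We arrange that $i_-$ and $i_+$ are consecutive chosen levels, and that $\gamma_i$ increases by at most $\delta/2$ between any other two consecutive ones. Expand \eqref{section} successively in the frames of these levels. This gives a sum of products of a first factor $\langle f,e_{i_0-1,a}\rangle$, entries of the transition matrices, and a last factor $\langle e_{i_2,a},\xi\rangle$. Lemma \ref{digits} describes the entries in terms of digits.

Now sum over the possible values of $c_{i_0-1},c_{i_1},c_{i_1+1},c_{i_2},c_{i_2+1}$, and substitute these values into the entries. None of these digits occurs in $b_*$. The indicator of the value of $c_{i_0-1}$ goes into $b_0$. The indicators for $c_{i_2},c_{i_2+1}$ go into $b_1$, and those for $c_{i_1},c_{i_1+1}$ form one more factor $b_k$.
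\end{proof}

We fix one such product. Where a factor is undefined, we set it equal to $0$. An index $k\ge2$ is called \emph{low} if $J_k\subset[i_0,i_1)$, and \emph{high} otherwise.

\subsection{Rigidity times for the factors}

Take independent, uniformly distributed integers
\[
n_0<N,\qquad u_0<M^{6\kappa},\qquad u_l<M^{4\nu},\qquad u_l'<M^{11\delta}\quad(1\le l\le T),\qquad s<S,
\]
and put
\[
p=\sum_{l=1}^Tm_lu_l,\qquad p'=\sum_{l=1}^Tm_l'u_l',\qquad n_1=n_0+p+p'+du_0 .
\]
By \eqref{growth} we have $Q_l\ll NM^{-1/2}$, so $n_1-n_0=o(N)$.

To each factor $b_k$ we attach a positive integer $h_k$. In each case we take the least admissible value.
\begin{itemize}
\item We put $h_0=dr$, where $1\le r\le M^{5\kappa}$ satisfies $\norm{rdP'(n_0+p')v}_W\le M^{-2\kappa}$. Such an $r$ exists by Dirichlet's theorem, and $h_0\le M^\nu$.
\item We put $h_1=1$.
\item For low $k$, we take $h_k\le M^{9\delta}$ with $D_{J_k}(h_kP'(n_1-p)v)\le1/A$ and $D_{J_k}(h_kh_0v)\le1/A$.
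\item For high $k$, we take $h_k\le M^{9\delta}$ with $D_{J_k}(h_kP'(n_1-p')v)\le1/A$.
\end{itemize}
The last two choices are possible by Lemma \ref{cover}. What matters is which variables the shifts do not depend on. None of them depends on $s$, and $h_0$ does not depend on $u_0$. If $k$ is high, then $h_k$ does not depend on $u_1',\ldots,u_T'$. Otherwise $h_k$ does not depend on $u_1,\ldots,u_T$.

For $\ell\in\{0,\ldots,I-1\}^L$ we define
\[
n(\ell)=n_1+s+\sum_{k<L}\ell_kh_k .
\]

\begin{lem}\label{shifts}
The following statements hold.
\begin{enumerate}
\item[(i)] The distributions of $n_1$ and of each $n(\ell)$ are within $o(1)$, in total variation, of the uniform distribution on $\{n<N\}$.
\item[(ii)] For each $k$ and $\ell$, with probability $1-o(1)$ we have $b_k(n(\ell))=b_k(n(\ell)-\ell_kh_k)+o(1)$.
\item[(iii)] Fix $\eta>0$. For all $k<L$, $1\le l\le T$ and $1\le b\le I$, the probability that $\norm{bP'(n_1)h_k\theta_{j_l}}<2\eta$ is at most $4\eta+o(1)$.
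\end{enumerate}
\end{lem}

\begin{proof}
(i) Condition on all variables except $s$. Since $\sum_{k\ge1}\ell_kh_k=o(S)$, deleting this sum changes the distribution by $o(1)$. Next condition on all variables except $u_0$. Since $\ell_0h_0=d\ell_0r$ and $r=o(M^{6\kappa})$, we may delete this term too. What remains is $n_0$ plus an independent variable of size $o(N)$. The same last remark applies to $n_1$.

(ii) Put $n=n(\ell)-\ell_kh_k$. By (i) and Lemma \ref{good} we may assume that $n$ and $n(\ell)$ are good. For $k=1$ the claim then follows from the second condition in the definition of a good integer, because $\xi$ and the frame are both parallel.

For the other $k$ we use \eqref{taylor}:
\[
z_{n(\ell)}-z_n=\ell_kh_kP'(n)v+\ell_k^2h_k^2v .
\]
Write $s'=s+\sum_{k'\ge1,\,k'\ne k}\ell_{k'}h_{k'}$, so that $s'\ll M^{10\rho}$.

Let $k=0$. Then $P'(n)=P'(n_0+p')+2(p+du_0+s')$. By the choice of $r$, Lemma \ref{periods}(a) and \eqref{d}, each of the vectors
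\[
h_0P'(n_0+p')v,\qquad h_0pv,\qquad ru_0d^2v,\qquad rs'dv,\qquad r^2d^2v
\]
is $O(M^{-2\kappa})$ modulo $W\Z^2$. So $z_{n(\ell)}$ is congruent to $z_n+y$ with $\abs y\ll M^{-2\kappa}$. The forms $\lambda_{i_0-1}$ and $\lambda_{i_0}$ have coefficients at most $M^\kappa$. Since $n$ is good, they take no integer value on the segment from $z_n$ to $z_n+y$. Along this segment the digit $c_{i_0-1}$ is constant and the frame of level $i_0-1$ is parallel. The claim follows from the uniform continuity of $f$.

Let $k\ge2$, and write $D=D_{J_k}$. On $J_k$ we have $\abs{\theta_i}\ll M^{-\kappa}$, so
\[
D(h_ks'v)+D(h_k^2v)\ll M^{10\rho+9\delta-\kappa}=M^{-41\delta}.
\]
If $k$ is low, we write $P'(n)=P'(n_1-p)+2(p+\ell_0h_0+s')$. The forms $\lambda_i$ with $i\in J_k$ have coefficients at most $M^{2\nu}$, so Lemma \ref{periods}(a) gives
\[
D(h_kpv)\ll M^{9\delta+4\nu+2\nu-7\nu}.
\]
If $k$ is high, we write $P'(n)=P'(n_1-p')+2(p'+\ell_0h_0+s')$. Now $\abs{\theta_i}\ll M^{-2\nu}$ on $J_k$. Together with Lemma \ref{periods}(b), this gives
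\[
D(h_kp'v)\ll M^{9\delta+11\delta-30\delta},\qquad D(h_kh_0v)\ll M^{9\delta-\nu}.
\]
In both cases the remaining terms are $O(1/A)$ by the choice of $h_k$. So $D(z_{n(\ell)}-z_n)\ll1/A$. Since $n$ is good, the two points have the same digits on $J_k$.

(iii) Recall that $\abs{\theta_{j_l}}\asymp1/Q_l$. Suppose first that $k$ is not high, and condition on all variables except $u_l$. Then $h_k\le M^\nu$ is fixed, and $bP'(n_1)h_k\theta_{j_l}$ runs through a progression with about $M^{4\nu}$ terms. Up to constants, its step lies between $M^{-3\nu}$ and $M^{-\nu}$.

If $k$ is high, we condition on all variables except $u_l'$. We get a progression with about $M^{11\delta}$ terms, whose step lies between $M^{-10\delta}$ and $M^{-\delta}$ up to constants.

In both cases the step tends to zero and the total length tends to infinity. So the progression has discrepancy $o(1)$ modulo $1$.
\end{proof}

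\subsection{Main result}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemmas \ref{good} and \ref{split}, it is enough to bound
\[
\mathcal S=\E_{n<N}\,b_*(z_n)\prod_{k<L}b_k(n).
\]
Let $\ell,\ell'$ be uniformly distributed in $\{0,\ldots,I-1\}^L$, independently of each other and of the earlier variables. Parts (i) and (ii) of Lemma \ref{shifts} give
\[
\mathcal S=\E\,b_*(z_{n(\ell)})\prod_{k<L}b_k\bigl(n(\ell)-\ell_kh_k\bigr)+o(1).
\]
The $k$-th factor in the product does not depend on $\ell_k$. We apply Fact \ref{box} with all variables except $\ell$ fixed, and then Jensen's inequality. This gives
\begin{equation}\label{cube}
\abs{\mathcal S}^{2^L}\le\E\prod_{\omega\in\{0,1\}^L}b_*\bigl(z_{n(\ell^\omega)}\bigr)+o(1).
\end{equation}

We next carry out the average over $s$. Define
\[
\bar z=z_{n_1}+P'(n_1)\sum_k\ell_kh_k\,v,\qquad w_\omega=P'(n_1)\sum_k\omega_k(\ell_k'-\ell_k)h_k\,v,\qquad\Phi(z)=\prod_\omega b_*(z+w_\omega).
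\]
None of these depends on $s$. By \eqref{taylor},
\[
z_{n(\ell^\omega)}=\bar z+sP'(n_1)v+w_\omega+\bigl(n(\ell^\omega)-n_1\bigr)^2v,
\]
and the last term has $D_*$-size $O(M^{2\nu-1/5})=o(1/A)$. With probability $1-o(1)$ all the integers $n(\ell^\omega)$ are good. In that case Lemma \ref{digits} shows that the product in \eqref{cube} equals $\Phi(\bar z+sP'(n_1)v+y)$ for every $y$ in the support of $\chi$. Averaging over $y$ with weight $\chi$, and then over $s$, we see that the expectation in \eqref{cube} is
\[
\E\int_{\R^2/W\Z^2}\Phi(\bar z+z)\,g_{n_1}(z)\,dz+o(1),
\]
where the measure is normalized. We have $\abs\Phi\le1$, and $g_{n_1}$ is a probability density. So Lemma \ref{short} and Lemma \ref{shifts}(i) allow us to replace $g_{n_1}$ by $1$:
\begin{equation}\label{haar}
\abs{\mathcal S}^{2^L}\le\E\,\Bigl|\int_{\T^2}\prod_\omega b_*(z+w_\omega)\,dz\Bigr|+o(1).
\end{equation}

It remains to check that most of the indices $j_l$ are isolating. Fix $l$, and put $\beta_k=P'(n_1)h_k\theta_{j_l}$, so that
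\[
\lambda_{j_l}(w_\omega)=\sum_k\omega_k(\ell_k'-\ell_k)\beta_k .
\]
By Lemma \ref{shifts}(iii), outside an event of probability $4LI\eta+o(1)$ we have $\norm{b\beta_k}\ge2\eta$ for all $k$ and all $1\le b\le I$. Assume this. Given $\omega\ne0$, choose $k$ with $\omega_k=1$ and fix all variables except $\ell_k'$. Then $\norm{\lambda_{j_l}(w_\omega)}<\eta$ for at most one value of $\ell_k'$. Hence $j_l$ fails to be $\eta$-isolating with probability at most
\[
4LI\eta+2^L/I+o(1).
\]

Let $0<\varepsilon<1/10$. Since $L$ is bounded by an absolute constant, we can choose first $I$ and then $\eta$ so that this probability is at most $\varepsilon+o(1)$. These choices do not depend on $T$. By Markov's inequality, with probability at least $1-2\varepsilon-o(1)$, at least $T/2$ of the indices $j_l$ are $\eta$-isolating. By \eqref{growth}, Lemma \ref{mean} applies with $R=M^{\delta/T-o(1)}\to\infty$. So \eqref{haar} gives
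\[
\abs{\mathcal S}^{2^L}\le2\varepsilon+C(\eta)T^{-1/2}+o(1),
\]
where $C(\eta)$ does not depend on $T$. We choose $T$ so that the second term is at most $\varepsilon$. Then $\abs{\mathcal S}^{2^L}\le3\varepsilon+o(1)$, uniformly over the products in Lemma \ref{split}. The bounds on $L$ and on the number of products do not depend on $\varepsilon$, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The slope is irrational, so by Theorem \ref{general} we may replace $f$ by $f_Y$. The characters of $Y=\R^2/\Lambda$ are given by rational vectors $k$, and $k\cdot v$ is irrational for every such $k\ne0$. By Weyl's theorem, $(y+n^2v)$ is equidistributed in $Y$ for every $y$. So the averages tend to $\int f_Y=\int_Xf\,d\mu$.
\end{proof}

\subsection{Examples}\label{examples}

\begin{proof}[Proof of Corollary \ref{billiard}]
Glue the four reflected copies of the table along corresponding sides. This gives a square-tiled surface $X$ and a continuous map from $X$ to the table, which sends $\mu$ to normalized area. A trajectory avoiding the corners is the image of a regular orbit with velocity $(\cos\vartheta,\sin\vartheta)$. Now apply Theorem \ref{main}.
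\end{proof}

\begin{proof}[Proof of Corollary \ref{modm}]
Take $m$ copies of $\T^2$, each slit along $\{0\}\times[0,\beta]$. Glue them so that crossing the slit from left to right increases the number of the copy by $1$ modulo $m$. Since $\beta$ is rational, the resulting surface $X$ is square-tiled after rescaling. A loop around an end of the slit permutes the copies cyclically. So the torus $Y$ is the original torus $\T^2$.

Let $v=(1,\alpha)$, and start at the point $(-1/2,\,y-\alpha/2)$ of copy $0$. Suppose first that the orbit avoids the ends of the slit. At time $k+1/2$ it crosses the circle $\{0\}\times\T$ at height $y+k\alpha$. So at time $n^2$ the number of its copy is congruent to the count in the statement.

For $0<b<m$, define $f$ on copy $j$ to be $e^{2\pi ibj/m}\sin^2(\pi z_1)$. This function is continuous on $X$, and $f_Y=0$. At integer times $\sin^2(\pi z_1)=1$ along our orbit. Theorem \ref{general} therefore gives Weyl's criterion modulo $m$.

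In general the orbit meets the ends of the slit at most twice. We then start it at a later integer time $k_0$ and use $P(n)=n^2-k_0$. For large $n$ this changes the count by a constant.
\end{proof}

\subsection{A comment on higher degree polynomials}

The degree of $P$ enters through \eqref{taylor}. When two shifts $h_k$ and $h_{k'}$ are combined, their interaction is $2h_kh_{k'}$. This is small and does not depend on $n$, so it can disturb only the lowest digits. For a cubic polynomial the interaction has size $Nh_kh_{k'}$, and it affects all digits up to scale $N$. Each shift would then have to satisfy one condition for every other shift, and Lemma \ref{cover} no longer gives shifts that are short enough.

\end{document}
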